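\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }

\title[Zero exponents and growth in the KZ cocycle]{Zero Lyapunov exponents and growth in the Kontsevich--Zorich cocycle}
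\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Filip proved that the zero Lyapunov exponents of the Kontsevich--Zorich cocycle are exactly those forced by its monodromy.
We strengthen the conclusion from subexponential growth to boundedness in mean square, with a sharp constant, on every translation surface.
In almost every direction, the Hodge norm of a class with zero exponent then stays between a positive constant and $t^{1/2+o(1)}$.
Square-tiled surfaces show that the exponent $1/2$ cannot be lowered.
We also read off the number of zero exponents from the period matrices of two surfaces in a Teichm\"uller disk.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zorich \cite{Zorich} found that the way a long leaf of a foliation winds around a surface is governed by finitely many numbers, the Lyapunov exponents of the Kontsevich--Zorich (KZ) cocycle.
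A cohomology class with exponent $\lambda$ has size $e^{\lambda t+o(t)}$ after time $t$ of the Teichm\"uller flow.
When $\lambda\neq0$, this gives its order of magnitude.
When $\lambda=0$, it leaves room for anything from $e^{-\sqrt t}$ to $e^{\sqrt t}$, and more.
This paper finds the optimal universal power bound in that case.

\para{Flat surfaces.}
The group $\SL_2\bR$ acts on each stratum of unit area translation surfaces $x=(X,\omega)$.
We write $g_t$ for the Teichm\"uller flow and $r_\theta$ for the rotations.
By Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, orbit closures are affine invariant manifolds $\cM$.
Each carries a natural ergodic invariant probability measure $\mu$, and all ergodic invariant probability measures arise this way.

The KZ cocycle is parallel transport in the real Hodge bundle $H^1$, which we equip with the Hodge norm $\norm{\cdot}$.
By a \emph{piece} we mean a continuous $\SL_2\bR$-invariant subbundle $E\subset H^1$ over $\cM$ which is preserved by the Hodge star.
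One example is $H^1$ itself, and others come from the decompositions in \cite{Filip_ss}.
Along an Oseledets regular orbit, $E^{<0}\subset E^{\le0}$ denote the spaces of classes with negative, respectively non-positive, exponent.
A class in $E^{\le0}\setminus E^{<0}$ is called \emph{neutral}.

\para{Zero exponents.}
Confirming a conjecture of Forni, Matheus and Zorich \cite{FMZ_zero} in a refined form, Filip \cite{Filip_zero} computed the number of zero exponents from the Zariski closure of the monodromy.
They occur only for compact groups, for $\operatorname{SU}_{p,q}$, and for $\operatorname{SO}^*_{2m}$ with $m$ odd.
Related work identifies the algebraic hull \cite{EFW}, realizes groups from Filip's list \cite{FFM,GR}, and proves simplicity of the spectrum in many cases \cite{AV,EMat,BDGGS}.

Less is known about the neutral classes themselves.
Invariant subbundles with only zero exponents are isometric for the Hodge norm \cite{FMZ_bundles,AEM}.
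In the non-compact cases the neutral Oseledets bundle carries an invariant norm (\cite[Prop.~3.2]{FMZ_zero}, \cite[Prop.~2.2, Rem.~4.6]{Filip_zero}), but this bundle is in general only measurable.
A measurable change of norm gives no rate of growth, and we know of no earlier bound for the Hodge norm better than $e^{o(t)}$.

\subsection{The main result}

For a subspace $U\subset E_x$, put $\norm{g|_U}^2_{\HS}=\sum_j\norm{g e_j}^2$, where $(e_j)$ is a Hodge-orthonormal basis of $U$.
For $v\in E^{\le0}$, let $|v|$ be the Hodge distance from $v$ to $E^{<0}$.

\begin{theorem}\label{thm:main}
Let $x$ be any unit area translation surface, and let $E$ be a piece of rank $2n$ over its orbit closure.
Let $2k$ be the number of zero exponents of $E$, which by Filip's theorem is the number forced by the monodromy.
\begin{enumerate}
\item[(i)] For every $g\in\SL_2\bR$, at least $2k$ singular values of $g\colon E_x\to E_{gx}$ are exactly $1$.
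Equivalently,
\[
\dim_\bC\big(E^{1,0}_x\cap g^{-1}E^{1,0}_{gx}\big)\ge k.
\]
Equality holds outside a discrete subset of the Teichm\"uller disk of $x$.
\item[(ii)] For every $t\ge0$,
\begin{equation}\label{eq:main}
\frac1{2\pi}\int_0^{2\pi}\Big(\norm{g_t|_{E^{\le0}(r_\theta x)}}^2_{\HS}+\norm{g_t|_{E^{<0}(r_\theta x)}}^2_{\HS}\Big)\,d\theta\ \le\ 2n.
\end{equation}
\item[(iii)] For almost every $\theta$, every neutral class $v$ at $r_\theta x$ and every $\varepsilon>0$,
\[
0<|v|\le\norm{g_tv}=o\big(t^{1/2}(\log t)^{1/2+\varepsilon}\big)\qquad(t\to+\infty),
\]
and $\liminf_{T\to\infty}\frac1T\int_0^T\norm{g_tv}^2\,dt<\infty$.
\end{enumerate}
\end{theorem}

The constant in \eqref{eq:main} is sharp: equality holds at $t=0$, and for all $t$ if $E$ is isometric.
It depends on neither $x$ nor $\cM$.

For generic points the logarithm disappears.
Let $E^0$ be the Oseledets bundle of exponent zero.
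The next result says that the cocycle on $E^0$ is conjugate to an isometric one by a square-integrable change of basis.

\begin{theorem}\label{thm:L2}
Let $E$ be a piece of rank $2n$ over $(\cM,\mu)$.
Then $|\cdot|$ is a $g_t$-invariant Euclidean norm on $E^0$.
If $f(x)=\sum_j\norm{v_j}^2$, for a $|\cdot|$-orthonormal basis $(v_j)$ of $E^0_x$, then
\[
\int_\cM f\,d\mu\le 2n.
\]
For $\mu$-almost every $x$ and all $v\in E^0_x$,
\[
\norm{g_tv}=o(t^{1/2})\qquad\text{and}\qquad\limsup_{T\to\infty}\frac1T\int_0^T\norm{g_tv}^2\,dt\le2n\,|v|^2.
\]
\end{theorem}

Given the invariant norm, one might expect neutral classes to be bounded, or to grow at most logarithmically.
This is false, and the square root is optimal.

\begin{theorem}\label{thm:sharp}
For every odd $N\ge3$ there is a square-tiled surface $x$, and a piece $E$ of rank $6$ with two zero exponents, with the following property.
For almost every $\theta$ and every neutral class $v\in E$ at $r_\theta x$,
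\[
\liminf_{T\to\infty}\frac{\log\max_{0\le t\le T}\norm{g_tv}}{\log T}\ \ge\ \frac12-\frac1{2N}.
\]
\end{theorem}

\subsection{Some consequences}

The last clause of \cite[Thm.~1.1]{Filip_zero} bounds the rank of the second fundamental form by the number of positive exponents.
That form is the derivative of the period matrix.
If we replace the derivative by a difference, the bound becomes an equality.

\begin{corollary}
Let $x$ be any translation surface.
Let $\Omega(gx)$ be the period matrix of $gx$, in a symplectic basis transported from $x$.
The number of positive KZ exponents of the orbit closure of $x$ is
\[
\max_{g\in\SL_2\bR}\rk\big(\Omega(gx)-\Omega(x)\big).
\]
\end{corollary}
\begin{proof}
The kernel of $\Omega(gx)-\Omega(x)$ is identified with the intersection of the two spaces $H^{1,0}$.
Apply Theorem~\ref{thm:main}(i) to $E=H^1$.
\end{proof}

\begin{corollary}
In Theorem~\ref{thm:L2}, the function $f^{1/2}$ is always in $L^2(\mu)$.
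For each $p>2$ there is a Teichm\"uller curve on which it is not in $L^p(\mu)$.
\end{corollary}
\begin{proof}
If $f^{1/2}\in L^p$, then $\norm{g_tv}=o(t^{1/p})$ on $E^0$ almost everywhere, by the Borel--Cantelli lemma.
This contradicts Theorem~\ref{thm:sharp} for large $N$.
\end{proof}

\subsection{Outline of the paper}

Section~\ref{sec:disk} encodes the Hodge norm on a Teichm\"uller disk by a bounded harmonic function with matrix values.
Filip's count, which we use and do not reprove, gives its rank.
Theorem~\ref{thm:main}(i) follows quickly, and so does a description of the boundary values by Oseledets projections.

Section~\ref{sec:mean} contains the main step.
The Poisson formula becomes an exact identity for the size of the non-expanding classes, and subharmonicity transfers it to geodesics.

Section~\ref{sec:examples} constructs the examples.
Their monodromy has a large kernel, so the image of a geodesic under the period map sometimes retraces its steps.
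We count how often this happens.

\para{Some general remarks.}
Potential theory on Teichm\"uller disks was introduced into the subject by Forni \cite{Forni}.
The principle that zero exponents give a square-integrable conjugacy, through boundary values of a holomorphic function, comes from Kotani's theory of ergodic Schr\"odinger operators \cite{Kotani,KS}.
That rare stretches of reversed growth create polynomial tails is familiar from Kesten's work \cite{Kesten}.

We pass to finite covers whenever this is needed to remove orbifold points.
Hyperbolic metrics have curvature $-4$, so that $g_t$ has unit speed.

\section{The period map of a Teichm\"uller disk}\label{sec:disk}

In this section and the next, $x=(X,\omega)$ has orbit closure $\cM$, and $E$ is a piece of rank $2n$.
It has $2k$ zero exponents and $r=n-k$ positive ones.

\subsection{Setup}

For $z$ in the unit disk $\bD$, let $X_z$ be the complex structure in which $\omega+z\bar\omega$ is holomorphic.
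The Riemann surface underlying $g_tr_\theta x$ is $X_z$ with $z=e^{-2i\theta}\tanh t$.
Directions thus correspond to points $\xi=e^{-2i\theta}$ of the unit circle, and $d\xi$ denotes normalized Lebesgue measure there.
Parallel transport identifies all fibers of $E$ over the disk with one vector space, again called $E$.

On $E_\bC$ we have the flat hermitian form $h(u,v)=i\int u\wedge\bar v$.
Let $F(z)\subset E_\bC$ be the $(1,0)$ subspace of $X_z$, which depends holomorphically on $z$.
The form $h$ is positive on $F(z)$ and negative on its $h$-orthogonal complement $\overline{F(z)}$.
Let $C_z$ act by $1$ on $F(z)$ and by $-1$ on $\overline{F(z)}$.
The Hodge inner product is $(u,v)_z=h(C_zu,v)$.
It satisfies the standard bound \cite{Forni}
\begin{equation}\label{eq:lip}
\norm{v}_z\le e^{d(z,z')}\norm{v}_{z'}.
\end{equation}
Define the real operator $Q_z$ by $(u,v)_z=(Q_zu,v)_0$.
Then $Q_z=C_0C_z$, and its eigenvalues are the squared singular values of the cocycle from $0$ to $z$.

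In the decomposition $E_\bC=F(0)\oplus\overline{F(0)}$, the space $F(z)$ is the graph of a strict contraction $Z(z)$, holomorphic in $z$.
Put
\[
R(z)=\begin{bmatrix}0&Z(z)^*\\ Z(z)&0\end{bmatrix}.
\]
This is a bounded harmonic function with values in self-adjoint operators of trace zero.

\begin{lemma}\label{lem:cayley}
We have
\begin{equation}\label{eq:cayley}
Q_z=(1-R(z))(1+R(z))^{-1}.
\end{equation}
The eigenvalue $1$ of $Q_z$ has multiplicity $2\dim\ker Z(z)=2\dim(F(0)\cap F(z))$.
For each $v$, the function $z\mapsto\norm{v}^2_z$ is subharmonic.
\end{lemma}
\begin{proof}
The $h$-orthogonal complement of the graph of $Z$ is the graph of $Z^*$.
So $1+R$ maps $F(0)$ to $F(z)$ and $\overline{F(0)}$ to $\overline{F(z)}$.
Hence $C_z=(1+R)C_0(1+R)^{-1}$.
Since $C_0$ anticommutes with $R$, we get \eqref{eq:cayley}.
In particular $\ker(Q_z-1)=\ker Z\oplus\ker Z^*$.

Finally $Q_z=2(1+R)^{-1}-1$, and
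\[
\big((1+R)^{-1}v,v\big)_0=\sup_u\Big(2\operatorname{Re}(u,v)_0-\big((1+R)u,u\big)_0\Big)
\]
is a supremum of harmonic functions of $z$.
\end{proof}

\subsection{Two inputs}

Let $G$ be the Zariski closure of the monodromy of $H^1$ over $\cM$.

\begin{theorem}[Filip]\label{thm:filip}\leavevmode
\begin{enumerate}
\item[(a)] The group $G$ is reductive.
The Hodge components of a flat global section of any tensor construction on $H^1$ are flat.
\item[(b)] The number of zero exponents of $H^1$ equals the dimension of the subspace fixed by a maximal $\bR$-split torus of $G$.
\end{enumerate}
\end{theorem}

Part (a) is from \cite{Filip_ss}.
Part (b) is the main theorem of \cite{Filip_zero}, in the form proved there (Prop.~3.1, Cor.~4.4 and Thm.~5.4), summed over the flat irreducible summands.

\begin{theorem}[Chaika--Eskin {\cite[Thm.~1.2 and the note after it]{CE}}]\label{thm:CE}
For almost every $\xi$, the operators $(Q_{\xi\tanh t})^{1/2t}$ converge as $t\to\infty$.
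The eigenvalues of the limit are $e^{\lambda_j}$, where the $\lambda_j$ are the exponents of $E$ over $\cM$.
The spaces $E^{<0}_\xi$ and $E^{\le0}_\xi$ are the sums of its eigenspaces with eigenvalue $<1$ and $\le1$, respectively.
\end{theorem}

We call such $\xi$ \emph{regular}.
In \cite{CE} the norm comes from a fundamental domain, and the choice does not matter.
Indeed, by \cite[Thm.~1.1]{CE} the orbit visits a compact set at times $t_j\to\infty$ with $t_{j+1}/t_j\to1$, and \eqref{eq:lip} controls the times in between.

\subsection{The rank of the period map}

\begin{proposition}\label{prop:rank}
We have $\rk Z(z)\le r$ for all $z$, with equality outside a discrete set.
Moreover $\dim(F(z)\cap F(z'))\ge k$ for all $z,z'\in\bD$.
\end{proposition}
\begin{proof}
\textbf{Step 1:} the upper bound for $E=H^1$.

The operator $J_z=iC_z$ acts on a tensor of type $(p,q)$ by $i^{p-q}$.
By Theorem~\ref{thm:filip}(a), its action on a $G$-invariant tensor does not depend on $z$.
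So $Q_z=J_0^{-1}J_z$ fixes all $G$-invariant tensors.
A reductive group is the stabilizer of its invariant tensors \cite[Prop.~3.1]{Deligne}, hence $Q_z\in G(\bR)$.

The operator $Q_z$ is diagonalizable with positive eigenvalues.
The Zariski closure of the group it generates is therefore a connected $\bR$-split torus, and lies in a maximal one.
By Theorem~\ref{thm:filip}(b), $Q_z$ fixes a subspace of dimension at least $2k$.
Lemma~\ref{lem:cayley} gives $\rk Z(z)\le r$.

\textbf{Step 2:} the general case.

Along a regular ray, $r$ eigenvalues of $Q_z$ tend to infinity, so $Z$ has rank at least $r$ somewhere.
Since $Z$ is holomorphic, it has its maximal rank outside a discrete set.
These remarks apply both to $E$ and to its orthogonal complement $E'$, which is also a piece.
The maximal ranks for $E$ and $E'$ add up to the one for $H^1$, and so do the numbers of positive exponents.
By Step 1, the maximal rank for $E$ is exactly $r$.

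For the last claim, move the base point to $z'$.
\end{proof}

Together with Lemma~\ref{lem:cayley}, this proves Theorem~\ref{thm:main}(i).

\subsection{Boundary values}

Let $\Pi^{<}_\xi$ and $\Pi^{\le}_\xi$ be the projections onto $E^{<0}_\xi$ and $E^{\le0}_\xi$, orthogonal for $(\cdot,\cdot)_0$.

\begin{proposition}\label{prop:boundary}
At a regular $\xi$, the function $R$ has a radial limit $R(\xi)$, and
\begin{equation}\label{eq:boundary}
1+R(\xi)=\Pi^{\le}_\xi+\Pi^{<}_\xi.
\end{equation}
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:CE}, along the ray $r$ eigenvalues of $Q_z$ tend to $0$ and $r$ tend to $\infty$.
The corresponding spectral projections tend to $\Pi^<_\xi$ and $1-\Pi^\le_\xi$.
By Proposition~\ref{prop:rank}, the other $2k$ eigenvalues are exactly $1$ for large $t$.
Since $R=(1-Q_z)(1+Q_z)^{-1}$, the limit is $\Pi^<_\xi-(1-\Pi^\le_\xi)$.
\end{proof}

The next statement is a version of \cite[Prop.~2.2]{Filip_zero} which is valid on every disk.

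\begin{proposition}\label{prop:norm}
Let $\xi$ be regular and $v\in E^{\le0}_\xi$.
The distance from $v$ to $E^{<0}_\xi$ in the norm $\norm{\cdot}_z$ does not depend on $z\in\bD$.
\end{proposition}
\begin{proof}
Let $I\subset U$ be the complexifications of $E^{<0}_\xi\subset E^{\le0}_\xi$.
We have $h(I,U)=0$, because $h$ is flat and $|h(u,u')|\le\norm{u}_z\norm{u'}_z$, which tends to $0$ along the ray.

Let $W$ be the radial limit of $Z$, and $L$ its graph.
By \eqref{eq:boundary}, $R(\xi)^2$ is a projection of rank $2r$, so $W$ is a partial isometry of rank $r$.
The space $I$ is the $1$-eigenspace of $R(\xi)$, and $U=I\oplus\ker R(\xi)$.
It follows that
\[
L=I\oplus\ker W,\qquad \overline L=I\oplus\ker W^*,\qquad U/I=L/I\oplus\overline L/I.
\]

Fix $z$, and let $z'$ tend to $\xi$ in Proposition~\ref{prop:rank}.
We find that $N_z=F(z)\cap L$ has dimension at least $k$.
It meets $I$ trivially, since $h$ is positive on $F(z)$.
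So $L=I\oplus N_z$ and $U=I\oplus N_z\oplus\overline{N_z}$.

This last sum is orthogonal for $(\cdot,\cdot)_z$, because $C_z=\pm1$ on the last two summands and $h(I,U)=0$.
If $v=e+a+b$ accordingly, the squared distance from $v$ to $I$ is $h(a,a)-h(b,b)$.
The classes of $a$ and $b$ in $L/I$ and $\overline L/I$ do not depend on $z$, and $h$ descends to $U/I$.
\end{proof}

\section{Bounds in mean square}\label{sec:mean}

We first compute an average against harmonic measure, and then pass to geodesics.

\subsection{An identity}

For $z\in\bD$ and regular $\xi$, put
\[
\Phi(z,\xi)=\tr\big(Q_z(\Pi^\le_\xi+\Pi^<_\xi)\big).
\]
This is a sum of squared $z$-norms of vectors depending only on $\xi$.
So it is subharmonic in $z$, by Lemma~\ref{lem:cayley}.
The integrand in \eqref{eq:main} is $\Phi(\xi\tanh t,\xi)$.
Let $P(z,\xi)=(1-|z|^2)/|\xi-z|^2$ be the Poisson kernel.

\begin{proposition}[Key identity]\label{prop:key}
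For every $z\in\bD$,
\[
\int\Phi(z,\xi)\,P(z,\xi)\,d\xi=2n.
\]
\end{proposition}
\begin{proof}
A bounded harmonic function is the Poisson integral of its radial limits.
By \eqref{eq:boundary} and then \eqref{eq:cayley}, the integral equals
\[
\tr\big(Q_z(1+R(z))\big)=\tr\big(1-R(z)\big)=2n.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii) and (iii)}

The function
\[
m(\zeta)=\int\Phi(\zeta\xi,\xi)\,d\xi
\]
is continuous and subharmonic on $\bD$, and the left side of \eqref{eq:main} is $m(\tanh t)$.
For $t>0$, put $s=\sqrt{\tanh t}$.
Compare $m$ with its harmonic majorant on the disk of radius $s$.
The point $s^2$ has relative radius $s$ in this disk, so
\[
m(s^2)\le\int m(s\zeta)P(s,\zeta)\,d\zeta=\iint\Phi(s\zeta\xi,\xi)\,P(s,\zeta)\,d\zeta\,d\xi,
\]
where $\zeta$ now runs over the unit circle.
Substitute $\eta=\zeta\xi$.
As $|\zeta-s|=|\eta-s\xi|=|\xi-s\eta|$, we have $P(s,\zeta)=P(s\eta,\xi)$.
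By Proposition~\ref{prop:key},
\[
m(s^2)\le\int\Big(\int\Phi(s\eta,\xi)P(s\eta,\xi)\,d\xi\Big)d\eta=2n.
\]
At $t=0$ the integrand is $(2n-r)+r$.
This proves (ii).

For (iii), the lower bound $\norm{g_tv}\ge|v|$ is Proposition~\ref{prop:norm}.
Put $Y_t(\theta)=\norm{g_t|_{E^{\le0}(r_\theta x)}}_{\HS}^2$, so that $\norm{g_tv}^2\le Y_t\norm{v}^2$.
By (ii), the series
\[
\sum_{j\ge2}\frac{Y_j(\theta)}{j(\log j)^{1+2\varepsilon}}
\]
has finite integral.
Its terms therefore tend to zero for almost every $\theta$.
Letting $\varepsilon\to0$ along a sequence, and using \eqref{eq:lip} between integer times, gives the upper bound.
The last claim is Fatou's lemma applied to $\frac1T\int_0^TY_t\,dt$.
\qed

\subsection{Proof of Theorem~\ref{thm:L2}}

Almost every point has dense orbit in $\cM$, and $\mu$ is invariant under rotations.
So Proposition~\ref{prop:norm} shows that $|\cdot|$ is invariant.
Integrating \eqref{eq:main} gives
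\begin{equation}\label{eq:integrated}
\int\norm{g_t|_{E^{\le0}(x)}}^2_{\HS}\,d\mu(x)\le2n.
\end{equation}

Let $(v_j)$ be a $|\cdot|$-orthonormal basis of $E^0_x$.
Write $v_j=e_j+s_j$, with $s_j\in E^{<0}$ and $e_j$ Hodge-orthogonal to $E^{<0}$.
The $e_j$ are then Hodge-orthonormal.
Put $Y'_t(x)=\sum_j\norm{g_te_j}^2$, which has integral at most $2n$ by \eqref{eq:integrated}.
Invariance of $|\cdot|$ gives $f(g_tx)=\sum_j\norm{g_tv_j}^2$, so
\[
\big|f(g_tx)^{1/2}-Y_t'(x)^{1/2}\big|\le\Big(\sum_j\norm{g_ts_j}^2\Big)^{1/2}\longrightarrow0
\]
almost everywhere.
For $A>0$ the function $y\mapsto\min(y^2,A)$ is bounded and Lipschitz.
By invariance of $\mu$ and dominated convergence,
\[
\int\min(f,A)\,d\mu=\lim_{t\to\infty}\int\min(Y_t',A)\,d\mu\le2n.
\]
Now let $A\to\infty$.

Finally, $\norm{g_tv}^2\le f(g_tx)|v|^2$ on $E^0$, and $g_t$ is ergodic.
Birkhoff's theorem gives the bound on the averages.
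It also gives $f(g_jx)=o(j)$, which with \eqref{eq:lip} is the pointwise bound.
\qed

\section{Examples with fast growth}\label{sec:examples}

This section proves Theorem~\ref{thm:sharp}.
The mechanism is as follows.
In our examples, geodesic segments of length $t$ typically produce at most about $e^t$ different monodromy matrices.
So the second of two consecutive segments undoes the first with probability at least about $e^{-t}$.
Meanwhile a neutral class is stretched by almost $e^{t/2}$, and such an event occurs before time roughly $e^t$.

\subsection{The surfaces}

Fix an odd $N\ge3$, and put $\delta=1/N$ and $q_u(s)=s^2-2us+1$.
Let
\[
B=\bC\setminus\{0,1,-1\}\ \subset\ B'=\bC\setminus\{1,-1\}.
\]
For $u\in B$, let $X_u$ be the smooth projective curve given by
\[
y_1^2=s\,q_u(s),\qquad y_2^N=s-1,\qquad y_3^2=q_u(s)\,q_{-u}(s).
\]
It carries the holomorphic forms $\omega=ds/y_3$ and $\alpha_u=ds/(y_1y_2)$.

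The function $Y=(s+s^{-1})^2/4$ presents $X_u$ as a cover of the sphere branched only over $0,1,\infty,u^2$.
A direct computation gives
\[
16\,\omega^2=\frac{dY^2}{Y(Y-1)(Y-u^2)}.
\]
The map $u\mapsto u^2$ is a covering $B\to\bC\setminus\{0,1\}$.
Hence the pairs $(X_u,\omega)$ form a Teichm\"uller curve generated by a square-tiled surface $x$.
Its Teichm\"uller disk is the upper half-plane $\bH$, with $x$ at $i$, and $B=\Gamma\backslash\bH$ for a subgroup $\Gamma$ of finite index in $\PSL_2\bZ$.

Let $V\subset H^1(X_u,\bC)$ be the eigenspace of the deck group of $s$ which contains $\alpha_u$.
Its character is not real, so $V\oplus\overline V$ is the complexification of a flat piece $E$.
The map $v\mapsto v+\bar v$ identifies $V$ with $E$ and scales all Hodge norms by the same constant.
We work with $V$.

The space $V$ is the cohomology of a rank one local system on the sphere.
Its weights are $\frac12$ at $0$ and at the two roots of $q_u$, $\delta$ at $1$, and $\frac12-\delta$ at $\infty$.
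They add up to $2$.
By \cite[\S2]{DM}, $V$ has dimension $3$ and $V^{1,0}$ is the line spanned by $\alpha_u$.
So $h$ has signature $(1,2)$ on $V$.

The first two equations define a smooth family over $B'$, and $V$ comes from that family.
Thus the monodromy $\rho$ of $V$ is trivial on
\[
\cN=\ker\big(\Gamma=\pi_1B\longrightarrow\pi_1B'\big).
\]
This is a non-trivial normal subgroup of $\Gamma$, since it contains the loop around $u=0$.

\begin{lemma}\label{lem:hyp}
The periods of $\alpha_u$ are exactly the solutions of the third order equation satisfied by
\begin{equation}\label{eq:3F2}
{}_3F_2\Big(\tfrac12,\tfrac12,\tfrac12+\delta;\ \tfrac{1+\delta}2,\,1+\tfrac\delta2;\ \tfrac{1-u}2\Big).
\end{equation}
In particular the lines $V^{1,0}(z)$, for $z\in\bH$, span $V$.
\end{lemma}
\begin{proof}
Write $q_u(s)=(1-s)^2-\tau s$ with $\tau=2(u-1)$ small.
Take a fixed Pochhammer contour around $0$ and $1$, whose loop about $1$ also encloses both roots of $q_u$.
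It is a commutator, so it lifts to a closed curve.
On this contour, up to a constant,
\[
\alpha_u=\sum_{j\ge0}\frac{(\frac12)_j}{j!}\,\tau^j\,s^{j-\frac12}(1-s)^{-1-\delta-2j}\,ds,
\]
where $(a)_j$ is the rising factorial.
The integral of the $j$-th monomial is a non-zero constant, independent of $j$, times the beta value
\[
\mathrm B\big(j+\tfrac12,-\delta-2j\big)=\mathrm B\big(\tfrac12,-\delta\big)\,\frac{(\frac12)_j\,(\frac12+\delta)_j}{(-4)^j\,(\frac{1+\delta}2)_j\,(1+\frac\delta2)_j}.
\]
So \eqref{eq:3F2} is a period.

No upper parameter is congruent modulo $\bZ$ to a lower parameter or to $0$.
The equation therefore has irreducible monodromy \cite{BH}, and the analytic continuations of \eqref{eq:3F2} span its solution space.
They are all periods, and the space of periods has dimension at most $\dim V=3$.
\end{proof}

\subsection{Two rates}

Choose coordinates on $V=\bC\oplus\bC^2$ which are orthonormal at $i$ and adapted to the Hodge decomposition there.
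Then $V^{1,0}(z)$ is spanned by $e(z)=(1,\varphi(z))$, where $\varphi$ maps $\bH$ holomorphically to the unit ball.
Define $\sigma$ by $\tanh\sigma(z)=|\varphi(z)|$.

The computation in Lemma~\ref{lem:cayley} shows that the singular values from $i$ to $z$ are $e^{\sigma(z)},1,e^{-\sigma(z)}$.
So the exponents of $V$ are $\lambda,0,-\lambda$, and $E$ has each of them twice.
Projecting to $V^{1,0}(z)$ gives
\begin{equation}\label{eq:proj}
\norm{v}_z\ge\cosh\sigma(z)\cdot|h(v,e(z))|.
\end{equation}
Let $\Psi\colon\bH\to\bH$ be a lift of the inclusion $B\to B'$ to the universal covers.

\begin{lemma}\label{lem:rates}
Along almost every unit speed geodesic ray $z_t$ from $i$,
\[
\frac{\sigma(z_t)}t\to\lambda\ge\frac{1-\delta}2\qquad\text{and}\qquad\frac{d(\Psi(i),\Psi(z_t))}t\to\frac12.
\]
\end{lemma}
\begin{proof}
We use the Kontsevich--Forni formula \cite{Kontsevich,Forni,FMZ_bundles}.
For a real weight one variation over $B$, the sum of the positive exponents is $2/|\chi(B)|$ times the integral of the Chern form of the $(1,0)$ bundle with its Hodge metric.
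Here $|\chi(B)|=2$.

The map $\Psi$ is the period map of the uniformizing variation of the thrice punctured sphere $B'$.
(It is realized by the elliptic quotient $y_1^2=s\,q_u(s)$ of $X_u$.)
For it the integral is $1/2$, whether taken over $B'$ or over $B$.
This gives the second limit.

Since $\det V$ is flat, the Chern form of $E^{1,0}=V^{1,0}\oplus\overline{V^{0,1}}$ is twice that of $V^{1,0}$.
The positive exponents of $E$ add up to $2\lambda$, so
\[
\lambda=\frac1{4\pi}\int_{B'}\Delta\psi,\qquad\psi(u)=-\log h(\alpha_u,\alpha_u).
\]
The function $\psi$ is subharmonic, because locally it differs from $-\log(1-|\varphi|^2)$ by a harmonic function.

Now $h(\alpha_u,\alpha_u)$ is a hermitian form in the periods.
The local exponents of the equation in Lemma~\ref{lem:hyp} are
\[
0,\ \tfrac{1-\delta}2,\ -\tfrac\delta2\quad\text{at }u=1,\qquad 0,\ 1,\ 0\quad\text{at }u=-1,\qquad\tfrac12,\ \tfrac12,\ \tfrac12+\delta\quad\text{at }u=\infty.
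\]
Up to powers of logarithms, $h(\alpha_u,\alpha_u)$ is therefore $O(|u-1|^{-\delta})$, $O(1)$ and $O(|u|^{-1})$ near these three points.
Near each of them, the circular means of $\psi$ are convex in the logarithm of the radius.
Their limiting slopes are at most $\delta$ at $1$, at most $0$ at $-1$, and at least $1$ at $\infty$.
Green's formula gives $\int\Delta\psi\ge2\pi(1-\delta)$.
\end{proof}

\subsection{Words}

A \emph{word} is a sequence $w=(a_1,\dots,a_{2m})$ of positive integers, always of even length.
Put
\[
M_w=\begin{bmatrix}0&1\\1&a_1\end{bmatrix}\cdots\begin{bmatrix}0&1\\1&a_{2m}\end{bmatrix}.
\]
Let $[w]\subset(0,1)$ be the set of numbers whose continued fraction begins with $w$, and let $p(w)$ be its Lebesgue measure.
The reversed word $w^\top$ has matrix $M_w^\top$.
We use three classical facts about continued fractions (for the first and the last, see \cite{Khinchin}).
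\begin{enumerate}
\item[(C1)] With absolute constants, $p(ww')\asymp p(w)p(w')$ and $p(w^\top)\asymp p(w)$.
\item[(C2)] If $\xi\in[w]$, then $M_wi$ is within bounded distance of the ray from $i$ to $\xi$.
\item[(C3)] There is $\ell>0$ such that $d(i,M_wi)/m\to\ell$ for almost every $\xi$, where $w$ consists of the first $2m$ digits of $\xi$.
\end{enumerate}
Let $S(z)=-1/z$.
It fixes $i$, and $SM^\top=M^{-1}S$ for all $M\in\PSL_2\bZ$.

\begin{lemma}\label{lem:words}\leavevmode
\begin{enumerate}
\item[(a)] There is a finite set of \emph{steering} words, all of the same length, with this property: for any $g,g'\in\PSL_2\bZ$, some steering word $b$ has $gM_bg'\in\Gamma$.
\item[(b)] There are a word $w_*$ and an element $\kappa\in\cN$ with $M_{w_*}=\kappa S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_-=\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]$ and $T_+=\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$, so that $M_{(a,a')}=T_-^aT_+^{a'}$.
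In the finite quotient of $\PSL_2\bZ$ by the normal core of $\Gamma$, words of length two represent $T_-$, $T_+$ and the identity.
Hence words of one common length represent all its elements.
This gives (a).

Being non-trivial and normal in a lattice, $\cN$ contains a hyperbolic element.
After conjugating in $\Gamma$, both its fixed points lie in $(0,1)$.
For a high power $\kappa$ of this element, $M=\kappa S$ satisfies
\[
M[0,\infty]\subset(0,1),\qquad M^{-1}[-\infty,0]\subset(-\infty,-1).
\]
By the first inclusion $M$ has positive entries, so it is a product of the $T_\pm$, and the product begins with $T_-$.
By the second it ends with $T_+$.
Thus $M=M_{w_*}$ for some word $w_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

Fix a small $\varepsilon>0$.
Implicit constants below do not depend on $m$ or on the words involved.

\para{Step 1: three independent directions.}
By Fatou's theorem, $e(z)$ has non-tangential limits $e(\xi)$ almost everywhere.
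Their essential range over any interval spans $V$.
Otherwise, for some $v\ne0$, the bounded holomorphic function $h(e(z),v)$ would vanish on a boundary set of positive measure.
It would then vanish identically, against Lemma~\ref{lem:hyp}.

So we can choose a basis of $V$ with one vector in the essential range over $(0,1)$ and two in the essential range over $S(0,1)=(-\infty,-1)$.
Take small open neighborhoods $O_0,O_1,O_2$ of these vectors, in this order.
Then
\begin{equation}\label{eq:basis}
\max_j|h(v,e_j)|\gtrsim\norm{v}_i\ge|h(v,v)|^{1/2}\qquad\text{for all }v\in V,\ e_j\in O_j.
\end{equation}

\para{Step 2: typical words.}
For each word $w$, let $\hat w$ be $w$ followed by a steering word, chosen so that $M_{\hat w}\in\Gamma$.
Put
\[
z_0(w)=M_{\hat w}\,i,\qquad z_1(w)=z_2(w)=SM_w\,i.
\]
Let $\cW_j$ be the set of words of length $2m$ such that
\[
e(z_j(w))\in O_j\qquad\text{and}\qquad\sigma(z_j(w))\ge(\lambda-\varepsilon)\ell m.
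\]
For $j=0$ we also require $d(\Psi(i),\Psi(z_0(w)))\le(\frac12+\varepsilon)\ell m$.

The functions $\sigma$ and $\Psi$ are $1$-Lipschitz.
By (C2), (C3) and Lemma~\ref{lem:rates}, for almost every $\xi\in(0,1)$ with $e(\xi)\in O_0$, the first $2m$ digits of $\xi$ form a word in $\cW_0$ for all large $m$.
For $j=1,2$ the same holds with the condition $e(S\xi)\in O_j$.
Hence, for large $m$,
\begin{equation}\label{eq:typical}
\sum_{w\in\cW_j}p(w)\gtrsim1\qquad(j=0,1,2).
\end{equation}

\para{Step 3: collisions.}
For $w,w'\in\cW_0$, write $w\sim w'$ if $M_{\hat w}$ and $M_{\hat w'}$ have the same image in $\Gamma/\cN=\pi_1B'$.
This group acts discretely on the target of $\Psi$.
By comparing areas, it has $O(e^{2D})$ elements which move $\Psi(i)$ by at most $D$.
So there are $O(e^{(1+2\varepsilon)\ell m})$ equivalence classes.
By Cauchy--Schwarz and \eqref{eq:typical},
\begin{equation}\label{eq:collision}
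\sum_{w\sim w'}p(w)p(w')\gtrsim e^{-(1+2\varepsilon)\ell m}.
\end{equation}

\para{Step 4: good blocks.}
Let $A$ be any word.
Take $w_1\in\cW_1$, $w_2\in\cW_2$ and $w\sim w'$ in $\cW_0$.
Choose a steering word $b$ with $\gamma=M_AM_bM_{w_1}^\top\in\Gamma$.
We call
\[
b\ \ w_1^\top\ \ \hat w\ \ w_*\ \ (\hat w')^\top\ \ w_2
\]
a \emph{good block after $A$}.
All these blocks have the same length, which is $8m+O(1)$, and different quadruples give different blocks.
By (C1), \eqref{eq:typical} and \eqref{eq:collision}, given $\xi\in[A]$, the next digits form a good block with probability $\gtrsim e^{-(1+2\varepsilon)\ell m}$.

Suppose that they do.
Apply (C2) after $b$, after $\hat w$, and at the end of the block.
Since $SM^\top=M^{-1}S$, the ray to $\xi$ passes within bounded distance of the three points
\[
\gamma\,z_1(w_1),\qquad\gamma\,z_0(w),\qquad\gamma\,\nu\,z_2(w_2),\qquad\text{where }\nu=M_{\hat w}\,\kappa\,M_{\hat w'}^{-1}.
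\]
Here $\nu\in\cN$, because $w\sim w'$.

Take any $v\in V$, and put $v'=\rho(\gamma)^{-1}v$.
As $\rho(\nu)=1$, the norms of $v$ at these points equal the norms of $v'$ at $z_1(w_1)$, $z_0(w)$ and $z_2(w_2)$.
By \eqref{eq:proj} and \eqref{eq:basis}, one of them is
\begin{equation}\label{eq:large}
\gtrsim e^{(\lambda-\varepsilon)\ell m}\,|h(v,v)|^{1/2}.
\end{equation}
By \eqref{eq:lip}, the same bound holds at a nearby point of the ray.

\para{Step 5: conclusion.}
Cut the digits of $\xi$ into consecutive blocks of the length found in Step 4.
The probability that none of the first $\lceil e^{(1+3\varepsilon)\ell m}\rceil$ blocks is good is at most $\exp(-c\,e^{\varepsilon\ell m})$, for some $c>0$.
This is summable in $m$.
So for almost every $\xi\in(0,1)$ and all large $m$, one of these blocks is good.
By (C3), the bound \eqref{eq:large} is then reached before time $T_m=e^{(1+4\varepsilon)\ell m}$.

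We have $\log T_{m+1}/\log T_m\to1$, and $\varepsilon$ is arbitrary.
Hence, whenever $h(v,v)\ne0$,
\[
\liminf_{T\to\infty}\frac{\log\max_{0\le t\le T}\norm{v}_{z_t}}{\log T}\ge\lambda\ge\frac{1-\delta}2,
\]
where $z_t$ is the ray to $\xi$.
The $\Gamma$-translates of $(0,1)$ cover the boundary of $\bH$, and asymptotic rays give comparable norms.
So this holds for almost every boundary point.

It remains to check that neutral vectors are not $h$-null.
As in Proposition~\ref{prop:norm}, $V^{<0}$ is a null line and $V^{\le0}$ is its $h$-orthogonal complement.
In signature $(1,2)$, the only null vectors in that complement are those of the line itself.
\qed

\subsection{Further remarks}

Theorems~\ref{thm:main} and~\ref{thm:sharp} show that the best universal growth exponent for neutral classes is exactly $1/2$.
They do not determine the exponent of an individual manifold, and we have not settled the following finer points.

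\begin{question}
For a fixed $\cM$, is $f\in L^{1+\varepsilon}(\mu)$ for some $\varepsilon>0$?
Does the bound $o(t^{1/2})$ hold on every surface, in almost every direction?
\end{question}

The second statement holds for Veech surfaces, by Theorem~\ref{thm:L2}.
Filip's question of which groups on his list occur \cite[Question~5.5]{Filip_zero} is not addressed here.
Our bounds apply to all of them.

\end{document}
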